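# Mass confinement and convergence to equilibrium for the degenerate Keller–Segel equation in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carrillo, Hittmeir, Volzone and Yao proved that solutions of the Keller–Segel equation with diffusion $\Delta\rho^m$ converge to equilibrium in dimension two. They left dimensions $d\ge3$ open, because mass might escape to infinity. We solve this problem in every dimension $d\ge 3$ for $m>d/2$, with no symmetry or smallness assumption. The second moment stays bounded, the solution converges to a single steady state, and the energy converges at rate $t^{-2/d}$. For $m=d/2$ we prove convergence up to translations.

## 1. Introduction

Let $d\ge3$ and $\sigma_d=|S^{d-1}|$. We consider
$$\partial_t\rho=\Delta\rho^m-\operatorname{div}(\rho\nabla V),\qquad V=K*\rho,\qquad K(x)=\frac{|x|^{2-d}}{(d-2)\sigma_d},\tag{1}$$
on $\mathbb R^d$, in the diffusion-dominated regime $m>2-2/d$. The equation dissipates the energy
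$$F(\rho)=\frac1{m-1}\int\rho^m-\frac12\int\rho V .$$

### Previous results

Solutions are global and bounded [BRB]. For each mass there is exactly one steady state $\rho_\infty$ up to translation, and it minimizes $F$ [Li, LY, CHVY]. The main results on whether it attracts solutions are the following.

- Kim and Yao [KY] proved convergence for **radial**, compactly supported data.
- Carrillo, Hittmeir, Volzone and Yao [CHVY] proved convergence for general data in **dimension two**, where the potential grows at infinity. For $d\ge3$ they write: "We essentially cannot show that mass does not escape to infinity." The problem is restated in the survey [CCY, §2.3.3].
- For other potentials that are bounded at infinity, Shu proved convergence in dimension one for even data below an energy threshold [Sh1], and tightness of radial solutions in dimension two [Sh2].
- Deng [De] recently proved a spectral gap at the steady state for $m\ge2$.

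To my knowledge, convergence for general non-radial data was not known for any pair $(d,m)$ with $d\ge3$ in this regime, even up to translations.

### The result

Write $M_2(\rho)=\int|x|^2\rho$.

**Theorem 1.** *Let $d\ge3$, and let $0\le\rho_0\in L^1\cap L^\infty$ have positive mass, finite second moment and centre of mass $x_0$. Let $\rho$ solve (1) with initial datum $\rho_0$. Let $\rho_\infty$ be the steady state with the same mass, centred at $0$.*

1. *If $m\ge d/2$, then $\inf_y\|\rho(t)-\rho_\infty(\cdot-y)\|_{L^1}\to0$ as $t\to\infty$.*
2. *If $m>d/2$, then $\rho(t)\to\rho_\infty(\cdot-x_0)$ in $L^p$ for all $1\le p<\infty$. Moreover,*
$$\sup_{t\ge0}M_2(\rho(t))<\infty,\qquad F(\rho(t))-F(\rho_\infty)\le Ct^{-2/d}.$$

In dimension three, part 2 covers all $m>3/2$, including $m=5/3$ and $m=2$. The range $2-2/d<m<d/2$, which is $4/3<m<3/2$ when $d=3$, is not settled here.

### Method

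We adapt the scheme by which Squassina and Watanabe [SW], following [CPE], prove uniqueness of the limit for a quasilinear heat flow. They measure the solution modulo translations over a time window, control the remainder by non-degeneracy and energy monotonicity, and iterate a contraction. Sections 5 and 6 carry this out for (1).

That scheme assumes that the solution is uniformly localized, which is the open point here. The solution might split into many clusters of different sizes. In Section 3 we therefore separate out the translation mode of *every cluster at once*, by subtracting the internal variances of the clusters from $M_2$. A coercive Steiner inequality then plays the role of non-degeneracy.

Continuous Steiner symmetrization goes back to Brock [Br] and was applied to aggregation equations in [CHVY, Sh1]. The device of splitting a quadratic term off the kernel comes from [YY].

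## 2. Preliminaries

Put
$$\kappa=d(m-1)-(d-2)>0,\qquad p=p(\rho)=\tfrac m{m-1}\rho^{m-1}.$$
The scaling $\alpha\rho(\alpha^{(2-m)/2}x,\alpha t)$ preserves (1) and multiplies the mass by $\alpha^{\kappa/2}$. We therefore assume that the mass is $1$. We write $\rho(S)=\int_S\rho$.

We use three known facts.

**(A) Solutions** [BRB]. There is a unique global weak solution. It is continuous in time with values in $L^1$, conserves mass, and is bounded uniformly in time. For a.e. $t$ we have $\rho^m\in H^1$. Define $v$ and $D$ by
$$\rho v=\rho\nabla V-\nabla\rho^m,\qquad D=\int\rho|v|^2.$$
Then $\partial_t\rho+\operatorname{div}(\rho v)=0$. The energy inequality can be restarted at any time by uniqueness, so
$$F(\rho(t_2))+\int_{t_1}^{t_2}D\,dt\le F(\rho(t_1))\qquad(t_1\le t_2).$$

**(B) Steady states** [CHVY, Theorem 2.2; LY; KY, §2]. Every bounded probability density with $\rho^m\in H^1_{\rm loc}$ and $\nabla\rho^m=\rho\nabla V$ is a translate of $\rho_\infty$. The function $\rho_\infty$ is radially decreasing, its support is a ball $\overline{B_{R_0}}$, and it minimizes $F$. On this ball $V_\infty-p(\rho_\infty)$ is a constant $\lambda_\infty>0$.

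**(C) Minimizing sequences** [Li, §II]. Every sequence of probability densities with $F\to\min F$ is precompact in $L^1$ after translations. The strict subadditivity required in [Li] holds because the minimum at mass $\mu$ is a negative constant times $\mu^{1+2(m-1)/\kappa}$.

In particular $\int_0^\infty D\,dt<\infty$. By the superposition principle [AGS, Theorem 8.2.1], $\rho(t)$ is the law at time $t$ of a random absolutely continuous curve with $\dot\gamma=v(t,\gamma)$. Hence $M_2$ stays finite and $M_2'=2\int\rho v\cdot x$. The centre of mass is conserved because $\int\rho v=0$.

## 3. A corrected virial inequality

In this section constants depend only on $d$ and $m$. Let $\mathbb E$ and $\mathbb P$ refer to a uniformly random direction $\omega\in S^{d-1}$. Fix $\theta\in(0,1)$ with $\mathbb P(|\omega_1|\ge2\theta)\ge3/4$, and set
$$\Lambda=2\cdot16^d,\qquad C_1=(2/\theta)^d\Lambda .$$

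Fix a density threshold $h>0$. Call a set $B$ *admissible* for $\rho$ if either $B=\emptyset$, or $B$ is a ball of radius $R_B$ with
$$\rho(B)\ge\tfrac12,\qquad 2C_1h<(4R_B)^{-d}.$$
In both cases put $f=1-\rho(B)$.

**Proposition 2.** *There is a functional $\Psi_h$ with $0\le\Psi_h\le h^{-2/d}$ that is locally absolutely continuous along solutions. For a.e. $t$ and every $B$ admissible for $\rho(t)$, it satisfies*
$$\frac d{dt}(M_2-\Psi_h)+c\iint_{|x-y|\ge h^{-1/d}}\frac{\rho(x)\rho(y)}{|x-y|^{d-2}}\le\frac ChD+Ch^{m-1}f.\tag{2}$$

### 3.1. Scales

Define the averaged density
$$N(x,r)=\int\frac{\rho(z)\,dz}{\max(r,|x-z|)^d}.$$
It is nonincreasing in $r$, it is at most $r^{-d}$, and $N(x,0+)=\infty$ for $\rho$-a.e. $x$. Directly from the definition,
$$\begin{gathered}-\partial_rN(x,r)=d\,r^{-d-1}\rho(B(x,r)),\\ N(x,\alpha r)\le\alpha^{-d}N(x,r)\ \ (0<\alpha\le1),\qquad N(y,r)\le2^dN(x,r)\ \ (|x-y|\le r).\end{gathered}\tag{3}$$

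Let $r_x$ be the least $r$ with $N(x,r)\le2^{d+1}h$. Call a pair $(x,z)$ *far* if
$$\min\{N(x,|x-z|),\,N(z,|x-z|)\}\le\Lambda h .$$
This relation is symmetric, and for a far pair both numbers are at most $2^d\Lambda h$. By (3) and the bound $N\le r^{-d}$,
$$(x,z)\text{ is far whenever }|x-z|\ge r_x/8\ \text{ or }\ |x-z|\ge h^{-1/d}.\tag{4}$$

For $k=0,1,2$ put
$$G_k(x)=\frac1h\int_{\{z:\,(x,z)\text{ far}\}}\rho(z)|x-z|^{k-d}\,dz,\qquad W=h\int\rho\,G_2 .$$
If $(x,z_0)$ is far, the region $|z-x|\ge|z_0-x|$ contributes at most $N(x,|z_0-x|)/h\le2^d\Lambda$ to $G_0(x)$. Thus $G_0\le C$. Applying Cauchy–Schwarz twice gives
$$\mathcal J:=\int\rho|v|G_1\le C(DW/h)^{1/2}.\tag{5}$$

### 3.2. A coercive Steiner inequality

Fix a time with $\rho^m\in H^1$ and $D<\infty$, and fix an admissible $B$. Let $H=C_0h$, where $C_0\ge1$ will be chosen in Lemma 4.

Let $\nu$ be Lebesgue measure on the subgraph $\{(x,\eta):0<\eta<\rho(x)\}$. It is a probability measure with spatial marginal $\rho$. We write points of the subgraph as $a=(x,\eta)$ and $b=(y,\eta')$.

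Use the precise representative of $\rho^m$. For each direction $\omega$, on almost every line parallel to $\omega$, this function is absolutely continuous and tends to zero at both ends. Let $J(x,\eta)$ be the component containing $x$ of $\{\rho>\eta\}\cap(x+\mathbb R\omega)$.

Call this interval *cut* if $\eta<H$ and $J(x,\eta)\not\subset2B$. Here $2B$ is the concentric ball of twice the radius, or $\emptyset$ if $B=\emptyset$. Define the *segment* of $a$ by
$$I(a)=\begin{cases}J(x,\eta)&\text{if }J(x,\eta)\text{ is not cut},\\ J(x,H)&\text{if it is cut and }\rho(x)>H,\\ \{x\}&\text{if it is cut and }\rho(x)\le H.\end{cases}$$
The sets $I(a)\times\{\eta\}$ partition the subgraph, and the conditional measures of $\nu$ on them are uniform.

Let $\ell(a)$ be the length of $I(a)$, and let $s(a)$ be the $\omega$-coordinate of its midpoint. Then $s$ is a conditional expectation of $x\cdot\omega$, so $s\in L^2(\nu)$. Set
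$$A_\omega=\iint\frac{(s(a)-s(b))^2}{(|x-y|+\ell(a)+\ell(b))^d}\,d\nu(a)\,d\nu(b),\qquad A=\mathbb EA_\omega .$$

**Lemma 3.** *We have $\int s\,(v\cdot\omega)\,d\nu\le-cA_\omega+CH^{m-1}f$. In particular $A<\infty$.*

*Proof.* On $\{\rho>0\}$ we have $v\cdot\omega=\partial_\omega V-\partial_\omega p$. Both terms lie in $L^2(\nu)$, since $|\nabla K|*\rho$ is bounded.

*Pressure.* On $J=J(x,\eta)$ the function $p$ is absolutely continuous, and it equals $p(\eta)$ at both ends. If $J$ is not cut, then $s$ is constant on it, so $\int_Js\,\partial_\omega p=0$.

If $J$ is cut, each component of $J\cap\{\rho>H\}$ contributes zero for the same reason. With $p_H=\min(p,p(H))$ we therefore get
$$-\int_Js\,\partial_\omega p=-\int_J(x\cdot\omega)\,\partial_\omega p_H=\int_J\big(p_H-p(\eta)\big)\le p(H)|J|.$$
An interval not contained in $2B$ has at least a third of its length outside $B$. So the cut intervals have total $\nu$-measure at most $3f$. Hence $-\int s\,\partial_\omega p\,d\nu\le3p(H)f$.

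*Attraction.* Since $\partial_\omega K$ is odd,
$$\int s\,\partial_\omega V\,d\nu=\frac12\iint(s(a)-s(b))\,\partial_\omega K(x-y)\,d\nu\,d\nu .$$
Fix two segments on different lines, which covers almost all pairs. Let $\sigma=s(a)-s(b)$, and let $\Delta$ be the supremum of the distances between their points. The function
$$\widetilde K(z)=K(z)+\frac{|z|^2}{2\sigma_d\Delta^d}$$
is radially nonincreasing for $|z|\le\Delta$.

Let $x,y$ be independent and uniform on the two segments. Then $\widetilde K(x-y)=k((x-y)\cdot\omega)$, where $k(\xi)$ is a nonincreasing function of $|\xi|$ on the relevant range. The law of $(x-y)\cdot\omega$ is symmetric and unimodal about $\sigma$. It is therefore a mixture of uniform laws on intervals $[\sigma-u,\sigma+u]$ with $u\ge0$.

Since $\sigma\,(k(\sigma+u)-k(\sigma-u))\le0$ and $\sigma k'(\sigma)\le0$, the mean of $\sigma\,\partial_\omega\widetilde K(x-y)$ is nonpositive. So the mean of $\sigma\,\partial_\omega K(x-y)$ is at most $-\sigma^2/(\sigma_d\Delta^d)$. Finally, $\Delta\le|x-y|+\ell(a)+\ell(b)$. ∎

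The next lemma shows that long segments occur in few directions. Put $\ell_*(a)=\ell(a)\mathbf 1_{\{\ell(a)\ge r_x/2\}}$.

**Lemma 4.** *For $\nu$-a.e. $a$ we have $\mathbb E\,\ell_*(a)^2\le CG_2(x)$. If $C_0$ is large enough, depending only on $d$, then $A\ge cW$.*

*Proof.* Suppose that $N(x,r)\le C_1h$ and $\ell(a)\ge r$. We claim that $\rho>H$ on $I(a)$. Otherwise $I(a)\subset2B$, so $x\in2B$ and $r\le4R_B$. This gives $N(x,r)\ge\frac12(4R_B)^{-d}>C_1h$, a contradiction.

It follows that $\rho(x+u\omega)+\rho(x-u\omega)>H$ for $\ell(a)/4<u<\ell(a)/2$. Integrate this against $u^{k-1}du$ and average over $\omega$. For $k\in\{0,2\}$, whenever $N(x,r)\le C_1h$, we obtain
$$\mathbb E\big[\ell(a)^k\mathbf 1_{\{\ell(a)\ge r\}}\big]\le\frac CH\int_{|z-x|\ge r/4}\rho(z)|x-z|^{k-d}\,dz.\tag{6}$$
Taking $k=2$ and $r=r_x/2$, and using (4), proves the first assertion.

Now let $(x,y)$ be far, and take $r=\theta|x-y|$. By (3), both $N(x,r)$ and $N(y,r)$ are at most $C_1h$. By (6),
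$$\mathbb P(\ell(a)\ge r)\le CN(x,r/4)/H\le C/C_0,$$
and the same holds for $b$. Choose $C_0$ so that this bound is at most $1/4$.

With probability at least $1/4$ we then have $\ell(a)<r$, $\ell(b)<r$ and $|(x-y)\cdot\omega|\ge2r$. On this event $|s(a)-s(b)|\ge r$, so the integrand of $A_\omega$ is at least $c|x-y|^{2-d}$. Integrating over far pairs gives $A\ge cW$. ∎

### 3.3. The corrector

Fix $\zeta\in C_c^\infty((1,2))$ with $\zeta\ge0$ and $\int\zeta=1$. Define measures in the variables $(y,r)$ by
$$dQ_x=\frac dh\,r^{-d-1}\mathbf 1_{\{|x-y|<r\}}\,\rho(y)\,dy\,dr,\qquad dP_x=\zeta\big(N(x,r)/h\big)\,dQ_x .$$
By (3), for $\rho$-a.e. $x$ the image of $Q_x$ under $(y,r)\mapsto N(x,r)/h$ is Lebesgue measure on $(0,\infty)$. Hence $P_x$ is a probability measure. Using also (4), we have
$$Q_x\{r\ge r_x\}\le C,\qquad \int_{\{r\ge r_x,\ |x-y|\ge r/2\}}r^k\,dQ_x\le CG_k(x).\tag{7}$$

Let $dQ=\rho(x)\,dx\,dQ_x$ and $dP=\rho(x)\,dx\,dP_x$. The measure $Q$ is symmetric in $x$ and $y$. By (3), $P$-almost everywhere
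$$\max(r_x,r_y)\le r\le h^{-1/d}.$$
So the $x$-marginal of $P$ is $\rho$, and by (7) its $y$-marginal is at most $C\rho$. Define
$$\Psi_h=\frac12\int|x-y|^2\,dP\in[0,h^{-2/d}],\qquad X(x)=\int y\,dP_x .$$
One should think of $X(x)$ as the centre of the cluster containing $x$, and of $\Psi_h$ as the total internal variance of the clusters.

**Lemma 5.** *Along a solution, $\Psi_h$ is locally absolutely continuous, and for a.e. $t$*
$$\Big|\frac d{dt}\Psi_h-2\int\rho\,v\cdot(x-X)\Big|\le C\mathcal J.$$

*Proof.* First restrict to $r>\varepsilon$, and consider
$$\frac d{2h}\iint\rho(x)\rho(y)\,|x-y|^2\int_{\max(|x-y|,\varepsilon)}^\infty\zeta\big(N(x,r)/h\big)\,r^{-d-1}\,dr\,dx\,dy.$$
Represent $x$, $y$ and the integration variable $z$ in $N$ by independent copies of the random curve $\gamma$. The functions involved are bounded and Lipschitz, so we may differentiate in time. There are three terms.

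*The lower limit of integration* contributes only when $N(x,|x-y|)\le2h$. Its contribution is bounded by
$$\frac Ch\iint_{\rm far}\rho(x)\rho(y)\,|x-y|^{1-d}\,|v(x)-v(y)|\le C\mathcal J .$$

*The factor $\zeta(N/h)$* contributes only when $r\ge r_x$. For such $r$, the derivative of $N$ along the curves satisfies
$$\frac{r^2}h|\dot N(x,r)|\le\frac dh\int_{\{z:\,(x,z)\text{ far}\}}\rho(z)\,|x-z|^{1-d}\,|v(x)-v(z)|\,dz,$$
because only points with $|z-x|\ge r$ affect $\dot N$. By (7) this contribution is also bounded by $C\mathcal J$.

*The factor $|x-y|^2$* contributes $\int_{r>\varepsilon}(x-y)\cdot(v(x)-v(y))\,dP$.

The first two bounds are uniform in $\varepsilon$. The bounds on the marginals of $P$ let us send $\varepsilon\to0$ in the time-integrated relation. By the symmetry of $Q$, the third term becomes
$$2\int\rho\,v\cdot(x-X)+\int(x-y)\cdot v(x)\,\Big[\zeta\Big(\frac{N(y,r)}h\Big)-\zeta\Big(\frac{N(x,r)}h\Big)\Big]\,dQ .$$
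The bracket vanishes unless $r\ge r_x$. The region $|x-y|\ge r/2$ contributes at most $C\mathcal J$, by (7).

Suppose instead that $|x-y|<r/2$. Points $z\in B(x,r/2)$ contribute equally to $N(x,r)$ and $N(y,r)$. For all other $z$, both kernels are at most $C|x-z|^{-d}$. By (4),
$$r\,|N(x,r)-N(y,r)|/h\le CG_1(x).$$
By (7), this region also contributes at most $C\mathcal J$. ∎

**Lemma 6.** $\ \mathbb E\int|X(x)\cdot\omega-s(a)|^2\,d\nu(a)\le CA/h$.

*Proof.* Regard $P_x$ as a measure in $(b,r)$, by replacing $\rho(y)\,dy$ with $d\nu(b)$. Then
$$X(x)\cdot\omega-s(a)=\int\big(y\cdot\omega-s(b)\big)\,dP_x+\int\big(s(b)-s(a)\big)\,dP_x .$$

For fixed $r$, the measure $P_x$ is a constant multiple of $\nu$ restricted to $\{y\in B(x,r)\}$. So segments contained in $B(x,r)$ contribute zero to the first integral. For any other $b$, one of two things happens. Either $\ell(b)\ge r/2$, and then $\ell(b)=\ell_*(b)$. Or $\ell(b)<r/2$, and then $|x-y|\ge r/2$. The first integral is therefore bounded in absolute value by
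$$\int\big(\ell_*(b)+r\mathbf 1_{\{|x-y|\ge r/2\}}\big)\,dP_x .$$

In the second integral, if $\max(\ell(a),\ell(b))\ge r/2$, then $|s(a)-s(b)|\le3(\ell_*(a)+\ell_*(b))$. Otherwise $2r>|x-y|+\ell(a)+\ell(b)$. The integral of $h^{-1}r^{-d-1}$ over such $r$ is at most $Ch^{-1}(|x-y|+\ell(a)+\ell(b))^{-d}$.

Now apply Jensen's inequality to $P_x$ and integrate in $a$. Using (7) and the bounds on the marginals,
$$\int|X\cdot\omega-s|^2\,d\nu\le C\Big(\int\ell_*^2\,d\nu+\frac Wh+\frac{A_\omega}h\Big).$$
Average over $\omega$ and apply Lemma 4. ∎

*Proof of Proposition 2.* By Lemmas 3 and 6,
$$\int\rho\,v\cdot X=d\,\mathbb E\int(v\cdot\omega)(X\cdot\omega)\,d\nu\le-cA+Ch^{m-1}f+C(DA/h)^{1/2}.$$
By Lemma 5, (5) and Lemma 4,
$$\frac d{dt}(M_2-\Psi_h)\le2\int\rho\,v\cdot X+C(DA/h)^{1/2}.$$
Young's inequality bounds the right side by $-cA+CD/h+Ch^{m-1}f$. Since $A\ge cW$, (4) gives (2). ∎

We also need the value of the corrector on a concentrated density.

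**Lemma 7.** *If $B$ is an admissible ball, then*
$$\Big|\Psi_h-\frac12\iint_{B\times B}|x-y|^2\rho(x)\rho(y)\Big|\le Ch^{-2/d}f.$$

*Proof.* Pairs outside $B\times B$ have $P$-measure at most $Cf$, so they contribute at most $Ch^{-2/d}f$.

Let $x,y\in B$, and put $u=r^{-d}/h$. If $r\le2R_B$, then $N(x,r)/h>2$ and $u>4$. If $r\ge2R_B$, then $(1-f)u\le N(x,r)/h\le u$. So the density of $P$ with respect to $\rho(x)\rho(y)$ is
$$\int_0^4\big(\zeta(u)+O(f)\big)\,du=1+O(f).$$
Since $R_B\le h^{-1/d}$, the lemma follows. ∎

## 4. Convergence up to translations

Define the tail
$$\tau_L=\iint_{|x-y|\ge L}\rho(x)\rho(y).$$
Fix $r_0\ge1$ so large that $2C_1r_0^{-d}<(8R_0)^{-d}$.

**Lemma 8.** *Consider a time window $[t_0,t_0+T]$. Suppose either that $\varphi=1$, or that throughout the window $\rho(t)$ has mass at least $1-\varphi\ge\frac12$ in some ball of radius $2R_0$. Then for $r_0\le L\le R\le T^{1/d}$,*
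$$\frac1T\int_{t_0}^{t_0+T}\tau_L\,dt\le C\big(L^{-\kappa}\varphi+T^{-2/d}Z\big),$$
*where $C=C(d,m)$ and*
$$Z=1+M_2(t_0)+R^2\varphi+R^d\int_{t_0}^\infty D\,dt+TR^{-d(m-1)}\varphi .$$

*Proof.* Let $L\le r\le R$ and $h=r^{-d}$. In both cases $\Psi_h\le C(1+r^2\varphi)$; in the second case this follows from Lemma 7. Integrating (2) over the window gives
$$\sup M_2+\int_{t_0}^{t_0+T}\!\!\iint_{|x-y|\ge r}\frac{\rho(x)\rho(y)}{|x-y|^{d-2}}\,dt\le C\big(Z+Tr^{-d(m-1)}\varphi\big).$$
For $r=R$ the right side is at most $CZ$. We bound the time-averaged mass of pairs in three ranges.

- Pairs with $r\le|x-y|<2r$ have mass at most $C(r^{d-2}Z/T+r^{-\kappa}\varphi)$. Summing over $r=2^kL\le R$ gives at most $C(T^{-2/d}Z+L^{-\kappa}\varphi)$.
- Pairs with $R\le|x-y|\le T^{1/d}$ have mass at most $CT^{(d-2)/d}Z/T=CT^{-2/d}Z$.
- Pairs with $|x-y|\ge T^{1/d}$ have mass at most $4T^{-2/d}\sup M_2\le CT^{-2/d}Z$. ∎

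*Proof of Theorem 1, part 1.* Apply Lemma 8 with $\varphi=1$ and $R=\alpha T^{2/d^2}$, where $\alpha>0$ is fixed. Since $d\ge3$, we have $L\le R\le T^{1/d}$ for large $T$. The hypothesis $m\ge d/2$ says exactly that $1-2(m-1)/d\le2/d$. Therefore
$$\limsup_{T\to\infty}T^{-2/d}Z\le\alpha^d\int_{t_0}^\infty D\,dt+\alpha^{-d(m-1)}.$$
The upper long-time average of $\tau_L$ does not depend on $t_0$. Letting $t_0\to\infty$ and then $\alpha\to\infty$, we obtain
$$\limsup_{T\to\infty}\frac1T\int_0^T\tau_L\,dt\le CL^{-\kappa}\qquad(L\ge r_0).$$

It follows that the upper long-time average of
$$nD+\sum_{r_0\le2^k\le2^n}2^{k\kappa/2}\,\tau_{2^k}$$
is bounded independently of $n$. So there are times $t_n\to\infty$ with $D(t_n)\to0$ and $\tau_{2^k}(t_n)\le C2^{-k\kappa/2}$ for $r_0\le2^k\le2^n$.

For large $n$, some ball of fixed radius thus carries half the mass of $\rho(t_n)$. Translate its centre to $0$, and call the translated density $\rho_n$. For large $k\le n$, the mass of $\rho_n$ outside $B_{2^{k+1}}$ is at most $2\tau_{2^k}(t_n)$. Hence $(\rho_n)$ is tight.

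The gradients $\nabla\rho_n^m=\rho_n\nabla V_n-\rho_nv_n$ are bounded in $L^2$. So a subsequence of $\rho_n$ converges in $L^1$ to a bounded probability density. Along it $\nabla V_n$ converges uniformly and $\rho_nv_n\to0$ in $L^2$. The limit is therefore a steady state, and by (B) it is a translate of $\rho_\infty$.

On uniformly bounded probability densities, $F$ is Lipschitz for the $L^1$ norm. By monotonicity, $F(\rho(t))\downarrow F(\rho_\infty)=\min F$. Part 1 now follows from (C) and the uniqueness of the minimizer up to translation. ∎

## 5. Non-degeneracy

From now on constants may also depend on the $L^\infty$ bound of the solution. Put
$$q=\frac1{m-1},\qquad\beta(u)=\Big(\frac{m-1}m\,u_+\Big)^q,\qquad w_\infty=V_\infty-\lambda_\infty .$$
Then $-\Delta w_\infty=\beta(w_\infty)=\rho_\infty$, and $w_\infty'(r)<0$ for $r>0$. The function $U=\beta'(w_\infty)$ is radial, integrable, compactly supported and smooth near $0$. Also $\rho_\infty\in W^{1,1}$.

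The next lemma is the standard spherical-harmonics argument.

**Lemma 9.** *Suppose that $g\in L^1$ and $l\in\mathbb R$ satisfy $\int g=0$ and $g=U\phi$, where $\phi=K*g-l$. Then $l=0$ and $g=\xi\cdot\nabla\rho_\infty$ for some $\xi\in\mathbb R^d$.*

*Proof.* We have $-\Delta\phi=U\phi$. The function $\phi$ is smooth near $0$, is harmonic outside $\overline{B_{R_0}}$, and tends to $-l$ at infinity.

The radial solutions that are regular at $0$ are the multiples of $\phi_0=2w_\infty+(q-1)\,x\cdot\nabla w_\infty$. We compute
$$\int U\phi_0=2q-d(q-1)=q\kappa\ne0 .$$
Since $\int g=0$, the radial part of $\phi$ vanishes. In particular $l=0$.

Let $\psi(r)\not\equiv0$ be the coefficient in $\phi$ of a spherical harmonic of degree $k\ge1$. It satisfies
$$-\psi''-\frac{d-1}r\psi'+\frac{\mu_k}{r^2}\psi=U\psi,\qquad\mu_k=k(k+d-2).$$
The positive function $z=-w_\infty'$ solves the same equation with $k=1$. The Wronskian $r^{d-1}(z\psi'-z'\psi)$ tends to zero at $0$ and at $\infty$, and its derivative is $(\mu_k-\mu_1)r^{d-3}z\psi$.

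After changing sign if necessary, take a maximal interval on which $\psi>0$. There the Wronskian is nondecreasing. It would be positive at a left endpoint other than $0$, and negative at a finite right endpoint. So the interval is $(0,\infty)$ and the Wronskian vanishes identically. Hence $k=1$ and $\psi$ is a multiple of $z$. Thus $\phi=\xi\cdot\nabla w_\infty$ for some $\xi$. ∎

For a probability density $\rho$, put
$$\delta=\inf_y\|\rho-\rho_\infty(\cdot-y)\|_1,\qquad E=F(\rho)-F(\rho_\infty).$$
When $\delta$ is small the infimum is attained, and $y$ denotes a minimizer.

**Lemma 10.**

*(a) If $\delta$ is small, then $\rho(\{|x-y|\ge2R_0\})\le CE\le C'\delta$.*

*(b) For each $L\ge2R_0$ there are $\delta_L,C_L>0$ with the following property. If $\delta\le\delta_L$ and $\rho^m\in H^1$, then*
$$\delta\le C_L\sqrt D+C\tau_L ,$$
*where $C$ is independent of $L$.*

*Proof.* Take $y=0$. As $\delta\to0$, both $V\to V_\infty$ and $\nabla V\to\nabla V_\infty$ uniformly.

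(a) The bound $E\le C\delta$ is the Lipschitz continuity of $F$. Choose $\tilde\lambda$ so that $\tilde\rho=\beta(V-\tilde\lambda)$ has mass one. Then $\tilde\lambda\to\lambda_\infty$ as $\delta\to0$. By convexity of $\rho\mapsto\rho^m$ and positive definiteness of $K$,
$$E\ge F(\rho)-F(\tilde\rho)\ge\int\big(p(\tilde\rho)-V+\tilde\lambda\big)(\rho-\tilde\rho)=\int(\tilde\lambda-V)_+\,\rho .$$
For small $\delta$ we have $\tilde\lambda-V\ge c>0$ outside $B_{2R_0}$. This proves (a).

(b) Let $\lambda$ be a median of $V-p$ on $B'=B_{R_0/2}$. Then $\lambda\to\lambda_\infty$ as $\delta\to0$. Put $w=V-\lambda$ and $\hat\rho=\beta(w)$. For small $\delta$, the function $\hat\rho$ vanishes outside $B_{2R_0}$, and $w\ge2\epsilon_0$ on $B'$ for a fixed $\epsilon_0>0$.

*Step 1: the dissipation controls $\rho-\hat\rho$.* The function $u=\max(p-w,-\epsilon_0)$ lies in $H^1(B')$ and has median zero. Where $u>-\epsilon_0$ we have $p\ge\epsilon_0$ and $\nabla u=-v$. Hence on $B'$ we have $|\nabla u|\le C\rho|v|$ and $|\rho-\hat\rho|\le C|u|$. Poincaré's inequality gives
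$$\int_{B'}|\rho-\hat\rho|\le C\sqrt D.\tag{8}$$

Let $S=\rho^m-\hat\rho^m$. Since $\nabla\hat\rho^m=\hat\rho\nabla V$,
$$\nabla|S|=|\rho-\hat\rho|\,\nabla V-(\operatorname{sgn}S)\,\rho v .$$
Let $\chi(r)\in[0,1]$ be a smooth cutoff. It vanishes for $r\le R_0/4$, equals $1$ on $[R_0/2,2L]$, and then decreases to $0$ at $3L$. Test the last identity with $\chi(|x|)\,x/|x|^d$. Using (8) and $|S|\le C|\rho-\hat\rho|$, we get
$$\int|\rho-\hat\rho|\,(-\partial_rV)\,\chi\,r^{1-d}\,dx\le\int|S|\,\chi'\,r^{1-d}\,dx+C\int\rho|v|\le C\sqrt D .$$
For $\delta\le\delta_L$ we have $-\partial_rV\ge c_L>0$ on the support of $\chi$. Also $\rho(B_{2R_0})\ge\frac12$, so $\rho(\{|x|\ge2L\})\le2\tau_L$. Together with (8), this gives
$$\|\rho-\hat\rho\|_1\le C_L\sqrt D+2\tau_L .$$

*Step 2: $\delta\le C\|\rho-\hat\rho\|_1$ for small $\delta$.* This statement does not involve $L$, so it will complete the proof. As in [SW], we normalize, pass to the linearized equation, and re-centre.

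Suppose the statement fails. Then there are densities $\rho_n$ with $0<\delta_n\to0$ and $\|\rho_n-\hat\rho_n\|_1=o(\delta_n)$. Set
$$\varepsilon_n=\delta_n+|\lambda_n-\lambda_\infty|,\qquad g_n=\frac{\rho_n-\rho_\infty}{\varepsilon_n},\qquad l_n=\frac{\lambda_n-\lambda_\infty}{\varepsilon_n},\qquad\phi_n=K*g_n-l_n .$$
Then $g_n=U_n\phi_n+o(1)$ in $L^1(\mathbb R^d)$, where $U_n$ is the difference quotient of $\beta$ between $w_n$ and $w_\infty$. The functions $U_n$ vanish outside $B_{2R_0}$, converge a.e. to $U$, and satisfy
$$0\le U_n\le\bar U:=C\big(1+|w_\infty|^{q-1}\big).$$

The weight $\bar U$ is radial and bounded near $0$. It is integrable on $B_{2R_0}$ because $w_\infty'(R_0)\ne0$. The trace inequality on spheres therefore gives
$$\int_{B_{2R_0}}\bar U|\psi|\le C\|\psi\|_{W^{1,1}(B_{2R_0})}\qquad\text{for all }\psi\in W^{1,1}(B_{2R_0}).$$

The sequence $(\phi_n)$ is precompact in $W^{1,1}(B_{2R_0})$ by the Riesz–Kolmogorov theorem. Indeed $\|g_n\|_1\le1$, the kernels $K$ and $\nabla K$ are locally integrable, and both are bounded and Lipschitz away from $0$.

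So along a subsequence $l_n\to l$ and $g_n\to g$ strongly in $L^1$. The pair $(g,l)$ satisfies the hypotheses of Lemma 9, and $\|g\|_1+|l|=1$. Hence $l=0$, $\delta_n/\varepsilon_n\to1$ and $g=\xi\cdot\nabla\rho_\infty$. But then
$$\|\rho_n-\rho_\infty(\cdot+\varepsilon_n\xi)\|_1=o(\delta_n),$$
which contradicts the definition of $\delta_n$. ∎

## 6. Confinement and uniqueness of the limit

We now prove part 2 of Theorem 1. Let $m>d/2$, so that $\vartheta:=2/d-1/m>0$. By part 1, $\delta(t)\to0$ and $E(t)\downarrow0$.

**Step 1: contraction over a window.** Let $T$ be large. We have $\int_T^\infty D\,dt\le E(T)$. By Lemma 10(a), Lemma 8 applies on $[T,2T]$ with $\varphi=CE(T)$. With $R=T^{1/(md)}$ it gives
$$Z\le C\big(1+M_2(T)+T^{1/m}E(T)\big).$$
For each fixed large $L$ and all sufficiently large $T$, Lemmas 8 and 10(b) yield
$$\frac1T\int_T^{2T}\delta\,dt\le C_L\Big(\frac{E(T)}T\Big)^{1/2}+C\big(L^{-\kappa}+T^{-\vartheta}\big)E(T)+CT^{-2/d}\big(1+M_2(T)\big).\tag{9}$$
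The left side is at least $cE(2T)$, with $c$ independent of $L$. Fix $L$ large, and apply Young's inequality to the first term on the right. For all $T$ beyond some $T_0$ we obtain
$$E(2T)\le\tfrac14E(T)+CT^{-2/d}\big(1+M_2(T)\big).\tag{10}$$
Next apply (2) and Lemma 7 with $h=T^{-1/m}$ and $B=B(y(t),2R_0)$. This gives
$$M_2(t)\le M_2(T)+C+CT^{1/m}E(T)\qquad(T\le t\le4T).\tag{11}$$

**Step 2: iteration.** Constants may now depend on the solution. Put
$$T_k=2^kT_0,\qquad a_k=T_k^{2/d}E(T_k),\qquad b_k=1+\sup_{t\le T_k}M_2(t).$$
By (10) and (11),
$$a_{k+1}\le\tfrac12a_k+Cb_k,\qquad b_{k+1}\le b_k+C+CT_k^{-\vartheta}a_k .$$
Since $b_k$ is nondecreasing, the first inequality gives $a_k\le Cb_k$. Since $\sum_kT_k^{-\vartheta}<\infty$, the second then gives $a_k+b_k\le C(k+1)$.

**Step 3: the second moment is bounded.** By (9) and Step 2, there are times $t_k\in[T_k,T_{k+1}]$ with
$$\delta(t_k)\le C(k+1)T_k^{-2/d}.$$
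Take $h=T_k^{-1/m}$. The mass outside $B(y(t),2R_0)$ is at most $\delta(t)$, so Lemma 7 gives
$$|\Psi_h(\rho(t))-M_2(\rho_\infty)|\le Ch^{-2/d}\delta(t)\qquad(t\ge T_k).$$
Integrate (2) from $t_k$ to $t_{k+1}$. The constants $M_2(\rho_\infty)$ at the two ends cancel, and we get
$$M_2(t_{k+1})-M_2(t_k)\le CT_k^{1/m}\big(\delta(t_k)+\delta(t_{k+1})+E(T_k)\big)\le C(k+1)T_k^{-\vartheta}.$$
The right side is summable, so $\sup_kM_2(t_k)<\infty$. Applying (11) with $T=t_k$ gives $\sup_tM_2(t)<\infty$. Then $a_k\le Cb_k\le C$, and monotonicity of $E$ gives $E(t)\le Ct^{-2/d}$.

**Step 4: the limit is unique.** Since $M_2$ is bounded, so are the centres $y(t)$. Suppose that $y(t)\to y_*$ along a sequence of times tending to infinity. Along that sequence $\rho(t)\to\rho_\infty(\cdot-y_*)$ in $L^1$. The bound on $M_2$ makes the first moments converge as well, so conservation of the centre of mass gives $y_*=x_0$.

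Hence $\rho(t)\to\rho_\infty(\cdot-x_0)$ in $L^1$. The uniform $L^\infty$ bound gives convergence in every $L^p$ with $p<\infty$. This completes the proof of Theorem 1. ∎
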